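\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[Theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\Pro{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Large deviations for the two-dimensional KPZ equation up to criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sample path large deviations principle for the height field of the KPZ equation on the plane, with noise of strength $\beta$ mollified at scale $\e$. The rate function is the action of weak noise theory, and the speed is the inverse renormalized coupling $\beta^{-2}-(2\pi)^{-1}\log(1/\e)$. We only require that this speed diverges, however slowly. The result therefore covers the subcritical regime, the quasi-critical regime and the weak disorder end of the critical window. The main step is a smoothing estimate for the normalized stochastic heat equation that is uniform in the initial condition.
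\end{abstract}

\section{Introduction}
We study the Kardar--Parisi--Zhang equation \cite{KPZ} for $(t,x)\in[0,1]\times\R^2$,
\begin{equation}\label{eq:kpz}
\begin{cases}
dh=\big(\tfrac12\Delta h+\tfrac12|\nabla h|^2-\tfrac12\beta^2R_\e(0)\big)dt+\beta\,dW^\e,\\
h(0,x)=h_0(x),
\end{cases}
\end{equation}
where $h_0$ is bounded and continuous. The noise is $W^\e=j_\e*W$, where $W$ is a cylindrical Wiener process on $L^2(\R^2)$ and $j$ is a smooth radial probability density supported in $B(0,\frac12)$. We write $j_r=r^{-2}j(\cdot/r)$ and $R_r=j_r*j_r$. The solution is $h=\log u$, where $u$ is the continuous, positive solution of the It\^o equation
\begin{equation}\label{eq:she}
du=\tfrac12\Delta u\,dt+\beta u\,dW^\e,\qquad u_0=e^{h_0}.
\end{equation}

Parabolic scaling leaves $\beta$ unchanged in two dimensions, and the effective strength of the noise depends logarithmically on the time scale $\tau$. We set
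\begin{equation}\label{eq:lambda}
\lambda(\tau)=\frac{2\pi}{\beta^2}-\frac12\log_+\frac{\tau}{\e^2},\qquad
\ell=\lambda(1)=\frac{2\pi}{\beta^2}-\log\frac1\e,\qquad g=\frac{2\pi}{\ell}.
\end{equation}

\begin{assumption}\label{ass}
The pair $(\e,\beta)$ runs through a sequence with $\e\to0$ and $\ell\to+\infty$.
\end{assumption}

In the subcritical regime $\beta^2=2\pi\hat\beta^2/\log(1/\e)$ with $\hat\beta\in(0,1)$, we have $g=\beta^2/(1-\hat\beta^2)$. The quasi-critical regime \cite{CCR} is $1\ll\ell\ll\log(1/\e)$. If $\ell$ converges to a finite limit, then $u$ has a random limit, the critical stochastic heat flow \cite{CSZ23,Tsai}, and the noise is no longer weak. Assumption \ref{ass} allows any approach to this critical window.

We are interested in deviations of order one of the centered height
\begin{equation}\label{eq:height}
h^\e(t,x)=\log u_t(x)+\frac12\log\frac{\lambda(0)}{\lambda(t)} .
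\end{equation}
Weak noise theory, with the renormalized coupling $g$, predicts that
\begin{equation}\label{eq:wnt}
\Pro(h^\e\approx h)\approx\exp\Big(-\frac1{2g}\int_0^1\!\!\int_{\R^2}\big(\partial_th-\tfrac12\Delta h-\tfrac12|\nabla h|^2\big)^2dx\,dt\Big).
\end{equation}
In dimension one the corresponding theory was developed in \cite{KK,MKV} and proved by Lin and Tsai \cite{LT}. Large deviations for singular equations that are subcritical in the sense of scaling can be obtained from a pathwise solution theory, as in \cite{HW}. No such theory is available for \eqref{eq:kpz} as $\e\to0$.

For $\hat\beta<1$ the one-point law of $\log u$ was found in \cite{CSZ17}. The fluctuations of the field were studied in \cite{CD} and shown to be Gaussian in \cite{Gu,CSZ20,NN}. Logarithms of the critical flow are treated in \cite{GT,BCC}, high moments in \cite{CZ,LW}, and lower tails in \cite{Nak}. The work closest to ours is that of Le Doussal \cite{LD}. He obtains the speed $1/g$ and the rate function by a non-rigorous resummation of diagrams, both for $\hat\beta<1$ and for the weakly disordered critical flow, and he analyzes the resulting variational problem. We know of no earlier proof of \eqref{eq:wnt} in two dimensions, even for small $\hat\beta$.

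Our main result, Theorem \ref{thm:main}, proves \eqref{eq:wnt} as a full large deviations principle on path space under Assumption \ref{ass} alone. Two estimates make this possible. Theorem \ref{thm:reg} shows that at each scale the normalized solution is spread out, whatever happened at larger scales, outside an event of probability $e^{-M\lambda(\tau)}$ with $M$ arbitrary. Theorem \ref{thm:bracket} shows that the It\^o correction in $\log u_t(x)$ is deterministic up to a vanishing error, at all points of a compact set at once, even during a large deviation. This correction diverges in the quasi-critical regime.

Several of our tools have well-known precedents. The passage from a superexponential replacement estimate to large deviations follows Kipnis, Olla and Varadhan \cite{KOV}. Two-particle correctors were used for planar coagulation by Hammond and Rezakhanlou \cite{HR}. The martingale decomposition of a free energy goes back to Comets and Neveu \cite{CN} and was applied to \eqref{eq:kpz} in \cite{NN}. The smoothing estimate is in the spirit of Nash \cite{Nash}.

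We proceed as follows. Section \ref{S:wnt} states the result and describes the obstacles. Section \ref{S:control} treats the deterministic control problem. Section \ref{S:reg} proves the smoothing estimate, and Section \ref{S:qv} uses it to identify two quadratic variations. Section \ref{S:ldp} completes the proof, and Section \ref{S:concl} lists some remaining questions. The Appendix contains the proof of a linear estimate.

\section{Weak noise theory in two dimensions and its obstacles}\label{S:wnt}
Let $p_t$ and $P_t$ be the kernel and the semigroup of $\frac12\Delta$, and let $w(y)=\exp(-2\sqrt{1+|y|^2})$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $|\cdot|_p$ for that of $L^p=L^p([0,1]\times\R^2)$. For $f\in L^2$, Lemma \ref{lem:wp} below gives a unique solution $z=z^f$, with $wz\in L^4$, of
\begin{equation}\label{eq:skeleton}
z_t=P_tu_0+\int_0^tP_{t-s}(f_sz_s)\,ds .
\end{equation}
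Let $\Y=C([0,1];H^{-2}_{\rm loc}(\R^2))$. Its topology is given by the seminorms $\sup_t|\omega h(t)|_{H^{-2}}$ with $\omega\in C_c^\infty$, and $d_\Y$ is a metric built from countably many of them.

\begin{Theorem}\label{thm:main}
For every $f\in L^2$ the function $h^f=\log z^f$ belongs to $\Y$ and determines $f$. Put $I(h^f)=\frac12|f|_2^2$, and $I=\infty$ elsewhere. Then $I$ has compact level sets. Under Assumption \ref{ass}, for every open $O\subset\Y$ and closed $F\subset\Y$,
\[
\liminf g\log\Pro(h^\e\in O)\ge-\inf_OI,\qquad
\limsup g\log\Pro(h^\e\in F)\le-\inf_FI .
\]
\end{Theorem}

If $h=h^f$ is smooth, then $f=\partial_th-\frac12\Delta h-\frac12|\nabla h|^2$, so this is \eqref{eq:wnt}.

\begin{Corollary}\label{cor:tails}
Let $\varphi\in C_c^\infty(\R^2)$ be a probability density. Let $(H^\e,H(f))$ be either of the pairs
\[
\big(\ip{h^\e(1),\varphi},\ip{h^f(1),\varphi}\big),\qquad
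\big(\log\ip{u_1,\varphi},\log\ip{z^f_1,\varphi}\big).
\]
Under Assumption \ref{ass}, for every $a\in\R$,
\[
\lim g\log\Pro(H^\e\ge a)=-\inf\{\tfrac12|f|_2^2:H(f)\ge a\}.
\]
The same holds with $\le$ in place of $\ge$ on both sides.
\end{Corollary}

\begin{Remark}
The second pair is the observable of \cite[(1.10)--(1.14)]{LD}. Since the sequence in Assumption \ref{ass} is arbitrary, a diagonal argument shows that the limits also hold in the critical window. That is, one may first take $\limsup$ or $\liminf$ as $\e\to0$ with $\ell$ fixed, and then let $\ell\to\infty$.
\end{Remark}

There are two obstacles. First, a deterministic shift of the noise produces the control $f$ at cost $|f|_2^2/(2\beta^2)$, which in general is too large. The optimal change of measure is a feedback that involves the microscopic structure of $u$. Second, $u$ converges only as a measure, and the logarithm is not continuous on measures. The centering in \eqref{eq:height} reflects this discontinuity. Theorem \ref{thm:main} therefore does not follow by contraction from a result for $u$.

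We now introduce the objects used to deal with these points. For a kernel $F$ write
\[
F[a,b]=\iint F(y-y')a(y)b(y')\,dy\,dy',\qquad F[a]=F[a,a].
\]
With $V=\beta^2R_\e\ge0$, the martingale $\beta\int\ip{a_s,dW^\e_s}$ has bracket $\int V[a_s]ds$. We often use the inequality
\begin{equation}\label{eq:bdg}
\big\|\sup_s|\mathcal M_s|\big\|_p\le C\sqrt p\,\big\|\ip{\mathcal M}_\infty^{1/2}\big\|_p,\qquad p\ge2,
\end{equation}
which holds with a universal $C$ for continuous Hilbert space valued local martingales started at zero \cite{Davis,KS}.

Fix $(t,x)$. For $s<t$ we write $\tau=t-s$ and
\[
v_s=p_\tau(x-\cdot)u_s,\qquad Z_s=\int v_s=P_\tau u_s(x),\qquad \mu_s=v_s/Z_s .
\]
Then $Z$ is a martingale with $Z_t=u_t(x)$, and
\begin{equation}\label{eq:N}
\log Z_s=\log Z_0+N_s-\tfrac12\ip N_s,\qquad dN=\beta\ip{\mu,dW^\e},\qquad d\ip N=V[\mu]\,ds .
\end{equation}
We write $N^{t,x}$ when the point matters. As $V\le C\beta^2\e^{-2}$, a time interval of length $2\e^2$ contributes at most $C\beta^2\le C/\ell$ to $\ip N$. For a smooth, even, compactly supported kernel $F(\xi)$, It\^o's formula gives
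\begin{equation}\label{eq:ito}
dF[v]=\big(\Delta F-\tau^{-1}\xi\cdot\nabla F+VF\big)[v]\,ds+2\beta\ip{(F*v)v,dW^\e}.
\end{equation}

Our corrector is the following kernel. Let $\chi_r(\xi)=\int_{|y|>|\xi|}R_r(y)dy$, so that $0\le\chi_r\le1_{B(0,r)}$ and $1-\chi_r(\xi)\le C|\xi|^2/r^2$. For $r\ge\e$ put
\[
K_r=\int_\e^r\chi_\rho\,\frac{d\rho}\rho=(R_r-R_\e)*\log|\cdot| .
\]
The equality is Newton's theorem. The kernel $K_r$ is smooth, radial and supported in $B(0,r)$. It satisfies $0\le K_r\le\log(r/\e)$ and $\xi\cdot\nabla K_r=\chi_\e-\chi_r$, as well as
\begin{equation}\label{eq:K}
\begin{gathered}
(\Delta+V)K_r=2\pi R_r-(2\pi\beta^{-2}-K_r)V,\\
\lambda(r^2)\le2\pi\beta^{-2}-K_r\le\lambda(r^2)+C\quad\text{on the support of }V.
\end{gathered}
\end{equation}
Constants never depend on $\e$ or $\beta$, and all probabilistic estimates are for $\ell$ large enough.

\section{The deterministic control problem}\label{S:control}
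Let $\X$ be the space of vaguely continuous paths $(z_t)_{t\le1}$ of nonnegative Radon measures with $z_0=u_0$. Convergence in $\X$ means uniform convergence of $\ip{z_t,\varphi}$ for each $\varphi\in C_c$. Define
\[
\Xi(z)=\sup_{s\le1,\ 0<\tau\le2,\ x\in\R^2}\tau^{1/16}e^{-|x|}\max\Big\{P_\tau z_s(x),\frac1{P_\tau z_s(x)}\Big\}\in[1,\infty]
\]
and $\X_\Lambda=\{\Xi\le\Lambda\}$. For $\rho\le1$ we have
\begin{equation}\label{eq:balls}
(wz_s)(B(y,\rho))\le C\Xi\rho^{15/8}e^{-|y|},\qquad\ip{z_s,w}\le C\Xi .
\end{equation}
Hence $\X_\Lambda$ is closed, and integration against continuous functions of size $O(w)$ is continuous on it. For $\delta\in(0,1]$ let $t_\delta=(t-\delta)_+$ and
\[
z^{(\delta)}_t=P_{t-t_\delta}z_{t_\delta},\qquad\Phi_\delta(z)=\log z^{(\delta)} .
\]
The map $\Phi_\delta:\X_\Lambda\to\Y$ is continuous.

Let $\mathcal T$ consist of the linear combinations of $w$ and functions in $C_c^\infty([0,1]\times\R^2)$. For $\psi\in\mathcal T$ set
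\begin{align*}
L_t(z,\psi)&=\ip{z_t,\psi_t}-\ip{z_0,\psi_0}-\int_0^t\ip{z_s,(\partial_s+\tfrac12\Delta)\psi_s}ds,\\
Q^r_t(z,\psi)&=\int_0^tR_r[\psi_sz_s]\,ds=\int_0^t\!\!\int|j_r*(\psi_sz_s)|^2dy\,ds .
\end{align*}
Both are continuous on $\X_\Lambda$. As $r\to0$, $Q_t^r$ converges to $Q_t(z,\psi)=\int_0^t\int\psi^2z^2$, which is read as $\infty$ if $\psi z$ has no square integrable density. Also $Q^r_t\le Q_t$.

\begin{Lemma}\label{lem:wp}
For $f\in L^2$, equation \eqref{eq:skeleton} has a solution with $wz\in L^4$. It is unique in this class, on any interval $[0,T]\subset[0,1]$ and without a sign condition. The norm $|wz^f|_4$ is bounded on bounded sets of $f$, and $f\mapsto z^f$ is continuous from $L^2$ to $\X$.
\end{Lemma}
\begin{proof}
Let $\mathcal GF(t)=\int_0^tP_{t-s}F_sds$. For $\tau\le1$ we have $w(y)p_\tau(y-y')\le Cp_{2\tau}(y-y')w(y')$, and $P_{2\tau}$ maps $L^{4/3}(\R^2)$ to $L^4(\R^2)$ with norm $C\tau^{-1/2}$. The Hardy--Littlewood--Sobolev inequality in time gives
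\[
|w\mathcal GF|_4+\sup_t|w\mathcal GF(t)|_{L^{4/3}(\R^2)}\le C|wF|_{4/3}.
\]
Moreover $|wfz|_{4/3}\le|f|_2|wz|_4$. Split $[0,1]$ into $O(1+|f|_2^2)$ intervals on each of which the $L^2$ norm of $f$ is at most $1/(2C)$. Solving successively shows that $z\mapsto z-\mathcal G(fz)$ is invertible in the weighted $L^4$ space, with a bound depending only on $|f|_2$. Existence, uniqueness and continuity follow. The solution is positive for $f\in C_c^\infty$ by the Feynman--Kac formula, so it is nonnegative in general.
\end{proof}

\begin{Lemma}\label{lem:weak}
Let $z\in\X$ satisfy $\Xi(z)<\infty$ and $wz\in L^2$, and let $f\in L^2$. If $L_1(z,\psi)=\iint\psi fz$ for all $\psi\in C_c^\infty([0,1]\times\R^2)$, then $z=z^f$.
\end{Lemma}
\begin{proof}
We have $wfz\in L^1$. By a spatial cutoff we may take $\psi_s=a(s)P_{t-s}\varphi$, with $\varphi\in C_c^\infty$ and $a$ smooth and supported in $[0,t)$. Letting $a$ approach $1_{[0,t)}$ gives \eqref{eq:skeleton}. Therefore
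\[
|w(z-z^{(\delta)})|_1\le C\delta,\qquad wz^{(\delta)}\le C\delta^{-1/16}.
\]
The set $\{wz>2C\delta^{-1/16}\}$ thus has measure at most $\delta$, for every $\delta\le1$. Together with $wz\in L^2$ this gives $wz\in L^4$, and Lemma \ref{lem:wp} applies.
\end{proof}

\begin{Lemma}\label{lem:log}
For any $a$ and $\Lambda$, $\Phi_\delta(z^f)\to\log z^f$ in $C([0,1];L^1_{\rm loc})\subset\Y$ as $\delta\to0$, uniformly over $f$ with $|f|_2\le a$ and $\Xi(z^f)\le\Lambda$. In particular $z^f>0$ almost everywhere for such $f$.
\end{Lemma}
\begin{proof}
Write $z=z^f$. On $[0,t)$ the function $s\mapsto\log P_\tau z_s(x)$ is locally absolutely continuous, with derivative $P_\tau(f_sz_s)(x)/P_\tau z_s(x)$. Since $P_\tau1_{B(0,D)}\le C_Dw^2$, for $\delta'<\delta$ we get
\begin{align*}
\int_{B(0,D)}|\Phi_{\delta'}(z)-\Phi_\delta(z)|(t,x)\,dx
&\le C\int_{t_\delta}^t\!\int\tau^{-1/16}w^2|f|z\,dy\,ds\\
&\le C\delta^{3/16}|f|_2|wz|_4 .
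\end{align*}
So $\Phi_\delta(z)$ is uniformly Cauchy. Its limit is $\log z$ because $z^{(\delta)}_t\to z_t$ in $L^1_{\rm loc}$.
\end{proof}

\section{Regularity of the normalized solution}\label{S:reg}
We measure the concentration of $\mu_s$ below its natural scale $\sqrt\tau$ by
\[
X_s=\iint\Big(1+\frac{\sqrt\tau}{|y-y'|+\e}\Big)\mu_s(y)\mu_s(y')\,dy\,dy'\ge1 .
\]

\begin{Theorem}\label{thm:reg}
The following hold for $\ell$ large enough.
\begin{enumerate}
\item[(i)] There are $c,C>0$ such that $\|\Xi(u)\|_{6n}\le C$ with $n=c\ell$.
\item[(ii)] For every $M$ there is $B$ such that, for all $t\le1$, $x\in\R^2$ and $\tau_0\in[\e^2,1]$,
\[
\Pro\big(X_s>B\text{ for some }s\ge0\text{ with }t-s\in[\tau_0,\tfrac32\tau_0]\big)\le e^{-M\lambda(\tau_0)} .
\]
\end{enumerate}
\end{Theorem}

The plan is to compare $\log X$ with a random walk that has a strong downward drift. In a time of order $X^{-2}$ the heat flow reduces $X$ by a large factor, and the noise prevents this only with exponentially small probability. The number of steps of the walk then controls $\ip N$.

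We work in one dyadic window of $\tau$ at a time. The function $u(\tau_0s,\sqrt{\tau_0}y)$ solves \eqref{eq:she} with the same $\beta$ and with $\e/\sqrt{\tau_0}$ in place of $\e$. This scaling replaces $\ell$ by $\lambda(\tau_0)$ and preserves $X$ and $\ip N$. In the next two lemmas we therefore assume
\begin{equation}\label{eq:window}
\e\le1,\qquad s\in[0,S],\qquad 1\le t-S<t\le2 .
\end{equation}
The initial condition is any positive continuous function of at most exponential growth, normalized so that $Z_0=1$. Equation \eqref{eq:she} preserves this class of functions. The constants in the two lemmas depend only on $j$, so by the strong Markov property they also apply conditionally at stopping times.

\begin{Lemma}\label{lem:linear}
Assume \eqref{eq:window} and let $Y_s=Z_s^2X_s$. There is $c_0>0$ such that, for $4\le p\le c_0\ell$ and $0<s\le S$,
\begin{gather*}
\big\|\sup_{s\le S}Y_s\big\|_p\le CX_0,\qquad
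\|\ip Z_s\|_p\le C\ell^{-1}(s+\e^2)^{1/2}X_0,\\
\|Y_s\|_p\le Cs^{-1/2}+C(p/\ell)X_0 .
\end{gather*}
\end{Lemma}
This lemma is proved in Appendix \ref{A:linear}.

\begin{Lemma}\label{lem:nash}
Assume \eqref{eq:window}. There is $c_1>0$ such that, for $4\le p\le c_1\ell$,
\begin{equation}\label{eq:nash1}
\big\|\sup_{s\le S}e^{c_1\ell\ip N_s}X_s\big\|_p\le CX_0 .
\end{equation}
If $S=1$ and $c_1\ell\ge4$, then for every $M$ there is $B$, independent of the initial condition, such that
\begin{equation}\label{eq:nash2}
\Pro\big(\sup_{1/2\le s\le1}X_s>B\big)\le e^{-M\ell}.
\end{equation}
\end{Lemma}
\begin{proof}
\emph{One step.} Let $\Theta$ be a large constant and $s_*=S\wedge\Theta X_0^{-2}$. Define
\[
\zeta=s_*\wedge\inf\{s:|Z_s-1|\ge\tfrac12\text{ or }\ip Z_s\ge\Theta/\ell\}.
\]
On $[0,\zeta]$ we have $X\le4Y$, and $\ip N_\zeta\le4\Theta/\ell$. Since $X_0\le3/\e$, Lemma \ref{lem:linear} gives $\|\ip Z_{s_*}\|_{c_0\ell}\le C\sqrt\Theta/\ell$. For $\Theta$ large, Markov's inequality and the exponential martingale inequality yield
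\[
\Pro(\zeta<s_*)\le e^{-c_0\ell}+2e^{-\ell/(8\Theta)}\le3e^{-\ell/(8\Theta)} .
\]
On $\{\zeta<S\}$, either $\zeta=\Theta X_0^{-2}$ or $\zeta<s_*$. In the first case we use the last bound of Lemma \ref{lem:linear}. In the second we use its first bound and the Cauchy--Schwarz inequality. For $4\le p\le c_0\ell/2$ this gives
\[
\|X_\zeta1_{\zeta<S}\|_p\le CX_0\big(\Theta^{-1/2}+p/\ell+e^{-\ell/(16\Theta p)}\big).
\]
Fix $\Theta$ large and then $c_1\le\log2/(4\Theta)$ small. For $p\le c_1\ell$ we obtain
\begin{equation}\label{eq:step}
\|X_\zeta1_{\zeta<S}\|_p\le\tfrac14X_0,\qquad\big\|\sup_{s\le\zeta}X_s\big\|_p\le CX_0,\qquad e^{c_1\ell\ip N_\zeta}\le2 .
\end{equation}

\emph{Iteration.} At time $\zeta$ renormalize the mass and repeat. This defines stopping times $0=\zeta_0\le\zeta_1\le\dots\le S$ with
\begin{equation}\label{eq:walk}
\|X_{\zeta_i}1_{\zeta_i<S}\|_p\le4^{-i}X_0 .
\end{equation}
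As $X\ge1$, the time $S$ is reached after finitely many steps almost surely. By \eqref{eq:step}, the left side of \eqref{eq:nash1} is at most $\sum_i2^{i+1}C4^{-i}X_0$. This proves \eqref{eq:nash1}.

\emph{Descent from an arbitrary state.} Take $p=c_1\ell$. Suppose that $y\ge4$, $X_0\le2y$ and $S\ge\frac12$. If $X>y$ throughout $[0,1/y]$, then every step started in this interval lasts at most $\Theta/y^2$. For $i=\lfloor y/\Theta\rfloor$ it follows that $\zeta_i\le1/y<S$ and $X_{\zeta_i}>y$. By \eqref{eq:walk}, this has probability at most $(2\cdot4^{-\lfloor y/\Theta\rfloor})^p$.

Now let $S=1$ and $y_0\ge4$. Apply the last bound successively to $y=2^my_0,\dots,2y_0,y_0$, where $X_0\le2^{m+1}y_0$, restarting each time that $X\le y$. If all stages succeed, then $X$ enters $[1,y_0]$ by time $2/y_0\le\frac12$. From that moment we use \eqref{eq:nash1}. The probability in \eqref{eq:nash2} is therefore at most
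\[
\Big(\sum_{m\ge0}2\cdot4^{-\lfloor2^my_0/\Theta\rfloor}\Big)^p+(Cy_0/B)^p .
\]
It remains to choose $y_0$ and then $B$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Since $h_0$ is bounded, $\mu_0\le Cp_t(x-\cdot)$ and so $X_0\le C$. For (ii), rescale by $\tau_0$. If $t\ge2\tau_0$, apply \eqref{eq:nash2} from time $t-2\tau_0$. Otherwise apply \eqref{eq:nash1} from time $0$, with $p=c_1\lambda(\tau_0)$.

For (i), extend $u$ to times $t\le7$. Apply \eqref{eq:nash1} with $p=c_1\ell/2$ successively to the windows $\tau\in[2^{-i-1}t,2^{-i}t]$, as long as $2^{-i-1}t\ge\e^2$. In each of them $\lambda\ge\ell/2$. The remaining time is at most $2\e^2$ and adds at most $C/\ell$ to $\ip N$. Hence
\[
\E\exp\big(\tfrac14c_1^2\ell^2\ip N_s\big)\le(14/\tau)^{C\ell},\qquad s<t\le7 .
\]
For $1\le|q|\le c_1\ell/4$, \eqref{eq:N} and the Cauchy--Schwarz and Jensen inequalities give
\[
\E(Z_s/Z_0)^q\le\big(\E e^{3q^2\ip N_s}\big)^{1/2}\le(14/\tau)^{Cq^2/\ell}.
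\]
Take $|q|=6n$ with $n=c\ell$ and $c$ small. Both $Z$ and $1/Z$ are submartingales, so Doob's inequality yields
\begin{equation}\label{eq:doob}
\big\|\sup_{s\le t-4^{-i}}Z_s^{\pm1}\big\|_{6n}\le C4^{i/32}.
\end{equation}

Given $s\le1$, $\tau\le2$ and $y$, choose $i\ge1$ with $\tau/16<4^{-i}\le\tau/4$. Choose $x\in2^{-i}\mathbb Z^2$ with $|x-y|\le2^{-i}$, and $t_\pm\in4^{-i}\mathbb Z$ with $t_--s\in[\tau/4,\tau/2]$ and $t_+-s\in[2\tau,3\tau]$. Then
\[
C^{-1}p_{t_--s}(x-\cdot)\le p_\tau(y-\cdot)\le Cp_{t_+-s}(x-\cdot).
\]
Since $u\ge0$, we may bound $\Xi(u)$ using only these grid points. Summing \eqref{eq:doob} over them gives
\[
\E\,\Xi(u)^{6n}\le C^{6n}\sum_{i\ge1}16^i\,4^{-6ni/32}\le C^{6n}.\qedhere
\]
\end{proof}

\section{Analysis of the quadratic variations}\label{S:qv}
From now on $n=c\ell$ is as in Theorem \ref{thm:reg} and $\Xi=\Xi(u)$. We use the bound $\Pro(|U|>a)\le(\|U\|_n/a)^{c\ell}$ without further comment.

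For $\psi\in\mathcal T$, $L_t(u,\psi)$ is a martingale with bracket $A_t(\psi)=\int_0^tV[\psi u]ds$. For an interval $J$ write $A(J)=\int_JV[wu]ds$. The first result explains why $\beta^2$ is replaced by $g$.

\begin{Lemma}\label{lem:replace}
For intervals $J\subset[0,1]$, $\psi\in\mathcal T$ and $r\in[\e,1]$,
\begin{gather}
\|A(J)\|_n\le C\ell^{-1}|J|^{1/2},\label{eq:AJ}\\
\big\|\sup_{t\le1}|g^{-1}A_t(\psi)-Q^r_t(u,\psi)|\big\|_n\le C_\psi\big(r+\ell^{-1}\log(e/r)\big).\label{eq:replace}
\end{gather}
\end{Lemma}
\begin{proof}
By \eqref{eq:balls},
\[
\sup_y\big((K_r+1_{B(0,r)})*(wu)\big)(y)\le C\Xi r,\qquad R_r[wu]\le C\Xi^2r^{-1/8}.
\]
Apply It\^o's formula to $K_r[\psi u]$. Besides $((\Delta+V)K_r)[\psi u]$, the drift contains the integral against $u(y)u(y')$ of
\[
\nabla K_r(y-y')\cdot\big(\nabla\psi(y)\psi(y')-\psi(y)\nabla\psi(y')\big)
+K_r(y-y')\big(\partial_s+\tfrac12\Delta_y+\tfrac12\Delta_{y'}\big)\big(\psi(y)\psi(y')\big).
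\]
Since $|\xi||\nabla K_r(\xi)|\le1_{|\xi|\le r}$, this is at most $C(K_r+1_{B(0,r)})(y-y')w(y)w(y')$ in absolute value. Thus \eqref{eq:K} gives
\begin{equation}\label{eq:corr}
\int_J\big((2\pi\beta^{-2}-K_r)V\big)[\psi u]\,ds=2\pi\int_JR_r[\psi u]\,ds+O(\Xi^2r)+\int_Jd\mathcal M,
\end{equation}
where $\mathcal M$ is a martingale with $d\ip{\mathcal M}\le C\Xi^2r^2V[wu]ds$.

The crude bound $A(J)\le C\beta^2\Xi^2\e^{-1/8}|J|$ shows that $\|A(J)\|_n$ is finite, and it proves \eqref{eq:AJ} when $|J|\le\e^2$. Otherwise take $\psi=w$ and $r=|J|^{1/2}$ in \eqref{eq:corr}. By \eqref{eq:bdg},
\[
\ell\|A(J)\|_n\le Cr+C\sqrt n\,r\|A(J)\|_n^{1/2},
\]
which gives \eqref{eq:AJ}. For general $\psi$ and $J=[0,t]$, the left side of \eqref{eq:corr} differs from $\ell A_t(\psi)$ by at most $C\log(e/r)A_1(w)$. So \eqref{eq:replace} follows from \eqref{eq:bdg} and \eqref{eq:AJ}.
\end{proof}

We turn to the bracket in \eqref{eq:N}. Write $\mu_s=\pi^{t,x}_su_s$, where $\pi_s^{t,x}=p_\tau(x-\cdot)/P_\tau u_s(x)$. For $t\le1$ and $x$ in a bounded set, the inequality $|\partial_\tau p_\tau|+|\nabla p_\tau|\le C\tau^{-1}p_{2\tau}$ and the definition of $\Xi$ give
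\begin{equation}\label{eq:pi}
\pi_s^{t,x}\le C\Xi\tau^{-2}w,\qquad|\partial_t\pi_s^{t,x}|+|\nabla_x\pi_s^{t,x}|\le C\Xi^3\tau^{-3}w .
\end{equation}

\begin{Theorem}\label{thm:bracket}
For all $D$ and $M$ there is $C$ such that, for $\ell$ large, with probability at least $1-e^{-M\ell}$,
\[
\sup_{0\le s\le t\le1,\ |x|\le D}\Big|\ip{N^{t,x}}_s-\log\frac{\lambda(t-s)}{\lambda(t)}\Big|\le C\ell^{-1/4}.
\]
\end{Theorem}
\begin{proof}
Choose $\Lambda$ so that $\Xi\le\Lambda$ and $A_1(w)\le1$ outside an event of probability $\frac12e^{-M\ell}$. The pathwise estimates below are made where these two bounds hold. Let $B$ be given by Theorem \ref{thm:reg}(ii) with $M+65$ in place of $M$. Constants may depend on $B$, $\Lambda$ and $D$.

We group the scales into blocks on which $\lambda$ doubles. Let $\tau_i=\e^2\vee\exp(-2(2^i-1)\ell)$. Fix $i\ge0$ with $\tau_i>\e^2$ and put $b=2^i\ell$. Then $\tau_{i+1}\ge e^{-4b}$, and $b-1\le\lambda(\tau)\le2b$ for $\tau\in[\tau_{i+1},2\tau_i]$.

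\emph{Step 1: one point.} Fix $t\le1$ and $|x|\le D+1$, and let $J$ be the interval of times $s\ge0$ with $t-s\in[\tau_{i+1},2\tau_i]$. It is covered by $Cb$ of the windows in Theorem \ref{thm:reg}(ii). So $X\le B$ on $J$, outside an event of probability $Cbe^{-(M+65)(b-1)}$. Assume that this bound holds.

Put $r=b\sqrt\tau$, $\kappa=K_r*\mu$ and $q=K_r[\mu]=K_r[v]/Z^2$. Note that $\partial_sK_r=-\chi_r/(2\tau)$. From \eqref{eq:ito}, \eqref{eq:K} and $dZ^{-2}=Z^{-2}(-2dN+3d\ip N)$ we get
\begin{equation}\label{eq:dq}
\begin{split}
dq={}&\frac1{2\tau}\big(\chi_r-2\chi_\e+4\pi\tau R_r\big)[\mu]\,ds+2\beta\ip{(\kappa-q)\mu,dW^\e}\\
&-\Big(\big((2\pi\beta^{-2}-K_r)V\big)[\mu]+4V[\kappa\mu,\mu]-3qV[\mu]\Big)ds .
\end{split}
\end{equation}

The bound $X\le B$ gives $\mu(B(y,\rho))^2\le3B\rho/\sqrt\tau$ for $\rho\ge\e$. Hence
\[
0\le\kappa,\,q\le\int_0^r\min\big\{1,(3B\rho/\sqrt\tau)^{1/2}\big\}\frac{d\rho}\rho\le C\log b .
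\]
By \eqref{eq:K}, the second line of \eqref{eq:dq} equals $-(\lambda(\tau)+O(\log b))\,d\ip N$.

In the first line, $\chi_\e[\mu]\le2B\e/\sqrt\tau$ and $\tau R_r\le Cb^{-2}$. By Jensen's inequality,
\[
\int\frac{|y-x|^2}{4\tau}\mu(y)\,dy\le\log\frac{2P_{2\tau}u_s(x)}{P_\tau u_s(x)}\le C+\log\frac1\tau\le Cb .
\]
Therefore $1-\chi_r[\mu]\le C/b$. Dividing \eqref{eq:dq} by $\lambda=\lambda(\tau)$ we obtain
\begin{equation}\label{eq:dN}
\Big(1+O\Big(\frac{\log b}b\Big)\Big)d\ip N=\Big(1+O\Big(\frac1b+\frac\e{\sqrt\tau}\Big)\Big)\frac{ds}{2\tau\lambda}-\frac{dq}\lambda+d\mathcal M .
\end{equation}
Here $\mathcal M$ is a martingale that vanishes at the left end of $J$, and $d\ip{\mathcal M}\le C(b^{-1}\log b)^2d\ip N$.

We have $ds/(2\tau\lambda)=d\log\lambda(t-s)$, and the integral of this over $J$ is at most $1$. The term containing $\e/\sqrt\tau$ integrates to $O(1/b)$ because $\tau\ge\e^2$. Since $1/\lambda$ is monotone, integration by parts gives $\int dq/\lambda=O(b^{-1}\log b)$ on every subinterval of $J$. By the exponential martingale inequality, outside an event of probability $2\exp(-b^{5/4})$,
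\[
|\mathcal M_s|\le b^{-1/4}+\tfrac12b^{3/2}\ip{\mathcal M}_s\qquad\text{for all }s\in J.
\]
Inserting these bounds in \eqref{eq:dN} shows first that $\int_Jd\ip N\le2$, and then that
\begin{equation}\label{eq:block}
\Big|\int_{J'}d\ip N_s-\int_{J'}d\log\lambda(t-s)\Big|\le Cb^{-1/4}\quad\text{for all intervals }J'\subset J .
\end{equation}

\emph{Step 2: all points.} Let $\eta=1/\lceil e^{21b}\rceil$. Apply Step 1 at each of the at most $Ce^{63b}$ points of $\eta\mathbb Z^3$ with $0<t\le1$ and $|x|\le D+1$. The exceptional probabilities, summed over these points and over $i$, total at most $\frac12e^{-M\ell}$ for large $\ell$.

Given $t\le1$ and $|x|\le D$, choose a grid point $(t',x')$ with $0\le t'-t\le\eta$ and $|x'-x|\le\eta$. If $t-s\in[\tau_{i+1},\tau_i]$, then $t'-s\in[\tau_{i+1},2\tau_i]$. Over any interval of such times $s$, \eqref{eq:pi} shows that the increments of $\ip{N^{t,x}}$ and $\ip{N^{t',x'}}$ differ by at most
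\[
C\eta\,\tau_{i+1}^{-5}A_1(w)\le Ce^{-b}.
\]
The increments of $\log\lambda$ also differ by at most $Ce^{-b}$. So \eqref{eq:block} holds at $(t,x)$ for these times.

Finally we sum over $i$, using $\sum_i(2^i\ell)^{-1/4}\le C\ell^{-1/4}$. For $\tau\le\e^2$, $\lambda$ is constant and $\ip N$ grows by at most $C/\ell$.
\end{proof}

\section{Proof of the large deviations principle}\label{S:ldp}
We first treat $u$. We then show that $\Phi_\delta(u)$ approximates $h^\e$ with superexponential accuracy. Let $\hat I(z)=\inf\{\frac12|f|_2^2:z=z^f\}$.

\begin{Theorem}\label{thm:she}
Under Assumption \ref{ass}, $u$ satisfies the large deviations principle in $\X$ with speed $1/g$ and good rate function $\hat I$. Each level set of $\hat I$ lies in some $\X_\Lambda$.
\end{Theorem}
\begin{proof}
\emph{Exponential tightness.} For $\varphi\in C_c^\infty(\R^2)$, \eqref{eq:bdg} and \eqref{eq:AJ} give $\|\ip{u_t-u_s,\varphi}\|_n\le C_\varphi|t-s|^{1/4}$. By Kolmogorov's criterion, the $\frac18$-H\"older seminorm of $\ip{u,\varphi}$ has $L^n$ norm at most $C'_\varphi$. Take a sequence $(\varphi_k)_{k\ge1}$ of such functions that is dense in $C_c$. The paths in $\X_\Lambda$ for which the $k$-th seminorm is at most $2^k\Lambda C'_{\varphi_k}$, for all $k$, form a compact set. Its complement has probability at most $(C/\Lambda)^n$.

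\emph{Upper bound.} Let $0<a<\hat I(z)$. We find a neighborhood $U$ of $z$ with $\limsup g\log\Pro(u\in U)\le-a$. We may discard events of probability at most $e^{-a/g}$. So, for a large $\Lambda$, we may assume that $u\in\X_\Lambda$ and $g^{-1}A_1(w)\le\Lambda$. Given $\psi$ and $\eta>0$, \eqref{eq:replace} also allows us to assume, for any fixed small enough $r$, that
\[
|g^{-1}A_1(\psi)-Q_1^r(u,\psi)|\le\eta .
\]

If $z\notin\X_\Lambda$, take $U=\X\setminus\X_\Lambda$. If $z\in\X_\Lambda$ and $Q_1(z,w)=\infty$, take $\psi=w$, $\eta=1$ and $r$ so small that $Q^r_1(z,w)>\Lambda+2$. A small neighborhood of $z$ is then excluded.

In the remaining case $wz\in L^2$, and we claim that some $\psi\in C_c^\infty$ satisfies $L_1(z,\psi)-\frac12Q_1(z,\psi)>a$. Otherwise $|L_1(z,\psi)|\le\sqrt{2a}\,|\psi z|_2$ for all $\psi$. The Riesz theorem and Lemma \ref{lem:weak} would then give $z=z^f$ with $\frac12|f|_2^2\le a$, a contradiction. With this $\psi$, and with $\eta$ and $U$ small, $u\in U$ implies $L_1(u,\psi)-\frac12g^{-1}A_1(\psi)>a$. That event has probability at most $e^{-a/g}$, since
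\[
\mathcal E_t(\psi)=\exp\big(g^{-1}L_t(u,\psi)-\tfrac12g^{-2}A_t(\psi)\big)
\]
is a supermartingale.

\emph{Lower bound.} By Lemma \ref{lem:wp} it suffices to consider neighborhoods of $z=z^f$ with $f\in C_c^\infty((0,1)\times\R^2)$. Then $\psi=f/z\in C_c^\infty$. Put
\[
\zeta=1\wedge\inf\{t:g^{-1}A_t(\psi)\ge|f|_2^2+1\},\qquad d\Q=\mathcal E_\zeta(\psi)\,d\Pro .
\]
This is a probability measure. Since $\E\mathcal E_\zeta(\psi)^2\le e^{C/g}$, we have $\Q(E)^2\le e^{C/g}\Pro(E)$ for every event $E$. Hence, for a large $\Lambda$ and with $\Q$-probability tending to one, $u$ lies in a fixed compact subset of $\X_\Lambda$ and $g^{-1}A_1(w)\le\Lambda$. Also the supremum in \eqref{eq:replace} tends to zero in $\Q$-probability as $\ell\to\infty$ and then $r\to0$.

Let $(\bar z,\bar\zeta)$ be a subsequential limit in law of $(u,\zeta)$ under $\Q$. Then $\bar z\in\X_\Lambda$ and $Q_1(\bar z,w)\le\Lambda+1$. Jointly with this convergence, $g^{-1}A_t(\varphi)\to Q_t(\bar z,\varphi)$ uniformly in $t$, for each $\varphi\in\mathcal T$. Mixed brackets converge by polarization. By Girsanov's theorem,
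\[
L_t(u,\varphi)-g^{-1}\int_0^{t\wedge\zeta}V[\varphi u,\psi u]\,ds
\]
is a $\Q$-local martingale, and its bracket $A_t(\varphi)$ tends to zero. Therefore, almost surely,
\[
L_1(\bar z,\varphi)=\int_0^{\bar\zeta}\!\!\int\varphi\psi\bar z^2\qquad\text{for all }\varphi\in C_c^\infty .
\]
By Lemma \ref{lem:weak}, $\bar z$ solves \eqref{eq:skeleton} with control $\psi\bar z1_{[0,\bar\zeta]}\in L^2$, and $w\bar z\in L^4$. On $[0,\bar\zeta]$ the difference $\bar z-z$ solves the linear equation with potential $\psi(\bar z+z)\in L^2$ and zero initial condition. It vanishes by the uniqueness in Lemma \ref{lem:wp}.

It follows that $g^{-1}A_\zeta(\psi)\to Q_{\bar\zeta}(z,\psi)\le|f|_2^2$, so $\Q(\zeta<1)\to0$. We conclude that $u\to z$ and $g\log\mathcal E_\zeta(\psi)\to\frac12|f|_2^2$ in $\Q$-probability. For every neighborhood $U$ of $z$ this gives $\liminf g\log\Pro(u\in U)\ge-\frac12|f|_2^2$.

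The matching local bounds imply that $\hat I$ is lower semicontinuous. With exponential tightness they give the full principle and compactness of level sets \cite[Lemma 1.2.18]{DZ}. The last assertion follows from the lower bound for the open set $\X\setminus\X_\Lambda$ and Theorem \ref{thm:reg}(i).
\end{proof}

\begin{Lemma}\label{lem:approx}
For every $\eta>0$,
\[
\lim_{\delta\to0}\,\limsup g\log\Pro\big(d_\Y(h^\e,\Phi_\delta(u))>\eta\big)=-\infty .
\]
\end{Lemma}
\begin{proof}
Define the continuous field
\[
G(t,x)=\log u_t(x)-\Phi_\delta(u)(t,x)+\tfrac12\big(\ip{N^{t,x}}_t-\ip{N^{t,x}}_{t_\delta}\big).
\]
By Theorem \ref{thm:bracket}, with probability at least $1-e^{-M\ell}$,
\[
h^\e-\Phi_\delta(u)-G=\frac12\log\frac{\lambda(t\wedge\delta)}{\lambda(t)}+O(\ell^{-1/4})
\]
uniformly in $t\le1$ and $|x|\le D$. The right side tends to zero uniformly for fixed $\delta$ and $M$. It is thus enough to prove that, for $\omega\in C_c^\infty$,
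\begin{equation}\label{eq:G}
\big\|\sup_{t\le1}|\omega G(t)|_{H^{-2}}\big\|_n\le C\delta^{3/32}.
\end{equation}

Let $|\varphi|\le1_{B(0,D)}$. By \eqref{eq:N} and the stochastic Fubini theorem,
\[
\ip{G(t),\varphi}=\beta\int_{t_\delta}^t\ip{\psi^t_su_s,dW_s^\e},\qquad\psi_s^t=\int\varphi(x)\pi_s^{t,x}dx=P_\tau\Big(\frac\varphi{P_\tau u_s}\Big).
\]
We have $|\psi_s^t|\le C\Xi\tau^{-1/16}w$. Let $J\subset[0,t]$ be a deterministic interval. Splitting $J$ dyadically towards its right end and using \eqref{eq:AJ}, we get $\|\int_J\tau^{-1/8}V[wu]ds\|_n\le C\ell^{-1}|J|^{3/8}$. By \eqref{eq:bdg},
\begin{equation}\label{eq:piece}
\Big\|\beta\int_J\ip{\psi_s^tu_s,dW_s^\e}\Big\|_n\le C|J|^{3/16}.
\end{equation}
In particular $\|\ip{G(t),\varphi}\|_n\le C\delta^{3/16}$.

Let $t<t'$ and $\rho=(t'-t)^{1/6}$. On the common interval $[t'_\delta,t-\rho]$, which may be empty, \eqref{eq:pi} gives $|\psi_s^{t'}-\psi_s^t|\le C\Xi^3(t'-t)^{1/2}w$. This interval therefore contributes at most $C(t'-t)^{1/2}$ to $\|\ip{G(t')-G(t),\varphi}\|_n$. The rest consists of at most three integrals over intervals of length at most $2\rho$, to which \eqref{eq:piece} applies. The total is at most $C(t'-t)^{1/32}$. Taking a geometric mean with the previous bound,
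\[
\|\ip{G(t')-G(t),\varphi}\|_n\le C\delta^{3/32}(t'-t)^{1/64}.
\]
Apply this to the real and imaginary parts of $\omega(x)e^{ik\cdot x}$. As $(1+|k|^2)^{-2}$ is integrable, Minkowski's inequality gives the same bound for $|\omega(G(t')-G(t))|_{H^{-2}}$. Since $G(0)=0$ and $n\to\infty$, Kolmogorov's criterion yields \eqref{eq:G}.
\end{proof}

We can now assemble the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:she} and Lemma \ref{lem:log}, $h^f\in\Y$ and $z^f>0$ almost everywhere. So $f=(\partial_tz^f-\frac12\Delta z^f)/z^f$ is determined by $h^f$. On the compact set $\{\hat I\le a\}$, the map $z\mapsto\log z$ is a uniform limit of the continuous maps $\Phi_\delta$. Its image $\{I\le a\}$ is therefore compact. The same argument shows that $f\mapsto h^f$ is continuous.

Given $a,\eta>0$, choose $\Lambda$ large and then $\delta$ small so that the following hold:
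\begin{itemize}
\item $\{\hat I\le a\}\subset\X_\Lambda$, and $d_\Y(\Phi_\delta(z),\log z)<\eta$ whenever $\hat I(z)\le a$;
\item eventually, $u\in\X_\Lambda$ and $d_\Y(h^\e,\Phi_\delta(u))\le\eta$ outside an event of probability $e^{-a/g}$.
\end{itemize}
This is possible by Theorems \ref{thm:reg} and \ref{thm:she} and Lemmas \ref{lem:log} and \ref{lem:approx}.

For the lower bound, let $h^f\in O$. Take $a>I(h^f)$, and $\eta$ such that $O$ contains the ball of radius $3\eta$ around $h^f$. Choose a neighborhood $U$ of $z^f$ such that $d_\Y(\Phi_\delta(z),\Phi_\delta(z^f))<\eta$ on $U\cap\X_\Lambda$. Then $\Pro(h^\e\in O)\ge\Pro(u\in U)-e^{-a/g}$, and Theorem \ref{thm:she} applies.

For the upper bound, let $0<a<\inf_FI$, and let $3\eta$ be less than the distance from $F$ to $\{I\le a\}$. The set $F'=\{z\in\X_\Lambda:d_\Y(\Phi_\delta(z),F)\le\eta\}$ is closed and does not meet $\{\hat I\le a\}$. Since $\Pro(h^\e\in F)\le\Pro(u\in F')+e^{-a/g}$, we get $\limsup g\log\Pro(h^\e\in F)\le-a$.
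\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tails}]
In both cases $H$ is continuous on $L^2$. It is convex on $C_c^\infty$ by the Feynman--Kac formula and H\"older's inequality, hence convex on $L^2$. Controls that are constant on a large ball show that it is unbounded above and below. Such a function has no local maximum or minimum. So $\{H\ge a\}$ is the closure of $\{H>a\}$, and $\{H\le a\}$ is the closure of $\{H<a\}$. The upper and lower bounds given by Theorems \ref{thm:main} and \ref{thm:she} therefore coincide.
\end{proof}

\section{Conclusions and open questions}\label{S:concl}
Weak noise theory describes the height field of the two-dimensional KPZ equation whenever the renormalized coupling $g$ tends to zero. At the level of large deviations, the small scales enter only through $g$ and the explicit centering in \eqref{eq:height}. Neither of these depends on the mollifier.

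Our argument uses It\^o calculus and a bounded initial height. It does not cover lattice polymers with general disorder or the narrow wedge initial condition. We also have not studied the minimizers of the action under a constraint. Their uniqueness and possible symmetry breaking are discussed in \cite{LD}, and by Theorem \ref{thm:main} these deterministic questions govern the shape of the conditioned interface.

\appendix
\section{Proof of Lemma \ref{lem:linear}}\label{A:linear}
Let $\gamma_\theta(\xi)=e^{-|\xi|^2/(2\theta)}$. This kernel is positive definite, so $\gamma_\theta[\cdot]^{1/2}$ is a Hilbert norm and $|\gamma_\theta*v|\le\gamma_\theta[v]^{1/2}$ pointwise. The Fourier transform shows that $\gamma_{m\theta}[v]\le m\gamma_\theta[v]$ for $m\ge1$. Below, $\theta$ and $\theta'$ range over the powers of $2$ in $[\e^2,1]$. Comparing kernels gives
\begin{equation}\label{eq:equiv}
\sum_\theta\theta^{-1/2}\gamma_\theta[v_0]\le CX_0,\qquad Y_s\le CZ_s^2+C\sum_\theta\theta^{-1/2}\gamma_\theta[v_s].
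\end{equation}

Let $\mathcal J_\theta$ be the family of intervals $[i\theta,(i+1)\theta]\cap[0,S]$ with $0\le i\theta<S$. For $J\in\mathcal J_\theta$ put
\[
a_{\theta,J}=\ell\,\Big\|\int_JV[v_s]ds\Big\|_p,\qquad x_{\theta,J}=\big\|\sup_{s\in J}\gamma_\theta[v_s]\big\|_p .
\]
Let $a_\theta=(\sum_Ja_{\theta,J}^p)^{1/p}$ and $x_\theta=(\sum_Jx_{\theta,J}^p)^{1/p}$. These numbers are finite, because $V$ is bounded and so $\sup_sZ_s$ has all moments. We bound each family in terms of the other.

\emph{Step 1: $x$ in terms of $a$.} For $s\le s'$ let $T_{s,s'}$ be the transition operator, acting on measures, of the Brownian bridge ending at $(t,x)$. It sends $y$ to a Gaussian point with mean $x+\alpha(y-x)$ and variance $\alpha(s'-s)$ in each coordinate, where $\alpha=(t-s')/(t-s)\in[\frac12,1]$. The mild form of \eqref{eq:she} shows that $s\mapsto T_{s,s'}v_s$ is a martingale with increment $\beta T_{s,s'}(v_s\,dW_s^\e)$. A Gaussian integral gives $\gamma_\theta[T_{s,s'}v]=\tilde\gamma[v]$, where, with $\sigma=s'-s$,
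\begin{equation}\label{eq:tilde}
\tilde\gamma=\frac\theta{\theta+2\alpha\sigma}\,\gamma_{(\theta+2\alpha\sigma)/\alpha^2}\le\frac\theta{\theta+\sigma}\,\gamma_{4(\theta+\sigma)} .
\end{equation}
Also $\tilde\gamma\ge\frac13\gamma_\theta$ if $\sigma\le\theta$.

In the norm $\gamma_\theta[\cdot]^{1/2}$, the bracket of this martingale has density
\[
(\tilde\gamma V)[v_s]\le\frac\theta{\theta+\sigma}V[v_s]\le2\sum_{\theta'\ge\theta}\frac\theta{\theta'}1_{\sigma\le\theta'}V[v_s].
\]
Let $s'\in J\in\mathcal J_\theta$. By \eqref{eq:bdg} with exponent $2p$,
\begin{equation}\label{eq:m}
\big\|\sup_{s\le s'}\gamma_\theta[T_{s,s'}v_s-T_{0,s'}v_0]\big\|_p\le m_{\theta,J}:=\frac{Cp}\ell\sum_{\theta'\ge\theta}\frac\theta{\theta'}\big(a_{\theta',J'}+a_{\theta',J''}\big).
\end{equation}
Here $J'\in\mathcal J_{\theta'}$ contains $J$, and $J''$ is its left neighbor, if there is one. Each interval of $\mathcal J_{\theta'}$ occurs for at most $2\theta'/\theta$ intervals $J$. Since $p\ge4$,
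\[
m_\theta:=\Big(\sum_Jm_{\theta,J}^p\Big)^{1/p}\le\frac{Cp}\ell\sum_{\theta'\ge\theta}(\theta/\theta')^{3/4}a_{\theta'} .
\]

Now let $s'$ be the right end of $J$. As $v_s\ge0$, we have $\gamma_\theta[v_s]\le3\gamma_\theta[T_{s,s'}v_s]$ for $s\in J$. If $\theta'$ is the smallest scale with $\theta'\ge\theta\vee s'$, then \eqref{eq:tilde} gives $\gamma_\theta[T_{0,s'}v_0]\le C(\theta/\theta')\gamma_{\theta'}[v_0]$. At most $\theta'/\theta$ intervals $J$ lead to the same $\theta'$. Hence
\begin{equation}\label{eq:xa}
x_\theta\le C\sum_{\theta'\ge\theta}(\theta/\theta')^{3/4}\Big(\gamma_{\theta'}[v_0]+\frac p\ell\,a_{\theta'}\Big).
\end{equation}

\emph{Step 2: $a$ in terms of $x$.} Let $J\in\mathcal J_\theta$, $r=\sqrt\theta$ and
\[
H_J=\sum_{\theta'\le\theta}\sup_{s\in J}\gamma_{\theta'}[v_s]^{1/2}.
\]
Since $K_r\le C\sum_{\theta'\le\theta}\gamma_{\theta'}$, on $J$ we have $K_r[v]\le CH_J^2$ and $K_r*v\le CH_J$. Furthermore,
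\[
2\pi R_r-\tau^{-1}\xi\cdot\nabla K_r\le C\theta^{-1}\gamma_\theta,\qquad 2\pi\beta^{-2}-K_r\ge\ell .
\]
Integrate \eqref{eq:ito} with $F=K_r$ over $J$ and use \eqref{eq:K}. We get
\[
\ell\int_JV[v]\,ds\le CH_J^2+2\beta\int_J\ip{(K_r*v)v,dW^\e}.
\]
The stochastic integral has bracket at most $CH_J^2\int_JV[v]ds$. So \eqref{eq:bdg} gives
\[
a_{\theta,J}\le C\|H_J^2\|_p+C(p/\ell)^{1/2}\|H_J^2\|_p^{1/2}a_{\theta,J}^{1/2},
\]
and thus $a_{\theta,J}\le C\|H_J^2\|_p$ when $p\le\ell$. By the Cauchy--Schwarz inequality, $H_J^2\le C\sum_{\theta'\le\theta}(\theta/\theta')^{1/4}\sup_J\gamma_{\theta'}[v]$. The $p$-th power of a supremum over $J$ is at most the sum of the $p$-th powers of the suprema over its subintervals in $\mathcal J_{\theta'}$. Hence
\begin{equation}\label{eq:ax}
a_\theta\le C\sum_{\theta'\le\theta}(\theta/\theta')^{1/4}x_{\theta'} .
\end{equation}

\emph{Step 3: closing the estimates.} Let $\bar a=\sum_\theta\theta^{-1/2}a_\theta$ and $\bar x=\sum_\theta\theta^{-1/2}x_\theta$. Because $\frac14<\frac12<\frac34$, summing \eqref{eq:xa} and \eqref{eq:ax} gives
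\[
\bar x\le CX_0+C(p/\ell)\,\bar a,\qquad\bar a\le C\bar x .
\]
If $p\le c_0\ell$ with $c_0$ small, then $\bar a+\bar x\le CX_0$ and $\sum_\theta\theta^{-1/2}m_\theta\le C(p/\ell)X_0$.

Since $d\ip Z=V[v]ds$, the bound on $\ip Z_s$ follows by taking the smallest $\theta\ge s$. Then \eqref{eq:bdg} gives $\|\sup_s(Z_s-1)^2\|_p\le C(p/\ell)X_0$, and the bound on $\sup_sY_s$ follows from \eqref{eq:equiv}. Finally, \eqref{eq:tilde}, \eqref{eq:m} and $Z_0=1$ give
\[
\|\gamma_\theta[v_s]\|_p\le\frac{2\theta}{\theta+s}+2m_\theta .
\]
As $\sum_\theta\theta^{1/2}/(\theta+s)\le Cs^{-1/2}$, the bound on $Y_s$ follows from \eqref{eq:equiv}. \qed

\end{document}
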